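\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\bc}{\mathbf c}
\newcommand{\ot}{\otimes}
\newcommand{\ul}{\underline}
\newcommand{\tW}{\widetilde W}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
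\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rep}{Rep}

\title{Quantum $D$-modules, cuspidal data and Langlands duality on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the category of strongly equivariant quantum $D$-modules on an arbitrary connected reductive group $G$, or equivalently the $G$-skein category of the two-torus, whenever $q$ is not a root of unity. It is a finite direct sum of module categories over explicit skew group algebras, indexed by cuspidal data. This establishes the generalized Springer decomposition conjectured by Gunningham, Jordan and Vazirani. The answer is symmetric under Langlands duality. It yields an equivalence between the categories of $q$-character sheaves for $G$ at $q=e^{\pi i\Psi}$ and for the dual group at $e^{-\pi i/\Psi}$. We also prove a Jordan decomposition of $q$-character sheaves into ordinary ones, and we find the simple modules for which Jordan's representations of the elliptic braid groups are all finite dimensional.
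\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, and suppose that $q$ is not a root of unity. In \cite{J1}, Jordan attaches to a module $M$ over the algebra $D_q(G)$ of quantum differential operators, and to a finite dimensional module $V$ over the quantum group, a representation $F_{n,V}(M)=(V^{\ot n}\ot M)^{\rm inv}$ of the elliptic braid group. For the vector representation of $SL_N$ one obtains modules over the double affine Hecke algebra. He raises the problem of understanding these functors on particular modules. They see only the strongly equivariant part of $M$, so one is led to ask for a description of the category $\cC_G$ of strongly equivariant $D_q(G)$-modules. This is also the category of modules over the $G$-skein category of the torus \cite{BZBJ,Co}, and it is one side of the quantum Betti geometric Langlands conjecture in genus one \cite{BZN}.

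Using the functors $F_{n,V}$, Gunningham, Jordan and Vazirani \cite{GJV1,GJV2} determined $\cC_G$ for $G=GL_N$ and $G=SL_2$. They conjectured \cite[Conjecture 1.10]{GJV1} that for every $G$ it has finitely many blocks, indexed by cuspidal data, and that each block is the category of modules over a smash product of a quantum torus $D_q(Z(L)^\circ)$ with a twisted group algebra of a finite group. The models are Lusztig's generalized Springer correspondence \cite{Lu1}, Gunningham's theorem on equivariant $D$-modules on a Lie algebra \cite{Gu}, and Li's theorem on character sheaves \cite{Li}. The method of \cite{GJV1,GJV2} rests on Schur--Weyl duality and is confined to type $A$.

In this paper we prove such a decomposition for every $G$, and we identify all of its terms. We show that $\cC_G$ is the category of quasi-coherent sheaves on an explicit stack $\bigsqcup[Y/N]$, where $Y$ is a coset of a subtorus of $G$ and $N$ is a subgroup of the extended affine Weyl group. No cocycles occur. This stack has a symmetry which cannot be seen in the definition of $\cC_G$: as an analytic stack, it is unchanged when $(G,\Psi)$ is replaced by $(G^\vee,-1/\Psi)$, where $q=e^{\pi i\Psi}$. We deduce that the categories of $q$-character sheaves of Langlands dual groups are equivalent. This is a categorical counterpart, for the torus, of the duality conjectured for skein modules in \cite{J2}.

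Our substitute for the double affine Hecke algebra is a category $\cS$ of Soergel bimodules over the functions on a maximal torus. We first show that $\cC_G$ is the category of modules over the trace of $\cS$. The comparison of quantum Harish-Chandra bimodules with $\cS$ which this requires is of the kind studied in \cite{El,CK,EE}. It is only a tool here, and we prove it by adapting arguments of Bernstein--Gelfand \cite{BG}, Bezrukavnikov--Finkelberg \cite{BF} and Sevostyanov \cite{Se}. We then compute the trace. The general plan, a Mackey formula together with a splitting of the cuspidal part, is that of \cite{Lu1,Gu}. The idea of assembling an affine trace from finite ones appears in \cite{LNY}, and the passage to integral Weyl groups is in the spirit of \cite{LY}. The new points are an algebraic Mackey formula for traces, the construction of the groups $N$ from Lefschetz classes of Rouquier complexes, and the transfer of the splitting from classical $D$-modules.

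Two limitations should be stated. We work with abelian categories only. Also, the cuspidal data of \cite{GJV1} are phrased in terms of parabolic restriction functors, whose construction is left open there. We do not construct these functors; our data are defined directly, and Theorem \ref{jordan} relates them to cuspidal character sheaves on centralizers.

Section 2 collects preliminaries and defines cuspidal data, and Section 3 states the results. Section 4 studies the category $\cS$ and its completions. In Section 5 we compare $\cS$ with the quantum group, and in Section 6 we split off the cuspidal objects. Section 7 contains the construction of the equivalence. Section 8 treats duality, the Jordan decomposition and examples.

\section{Preliminaries}

\subsection{Quantum groups}
Let $H\subset G$ be a maximal torus, with character lattice $\Lambda$, root lattice $Q$ and Weyl group $W$. Put $\fa=\Lambda\ot\mathbb R$ and $\fh^*=\Lambda\ot\C$. Fix a positive definite $W$-invariant rational form $(\,,)$ on $\fa$. It identifies the cocharacter lattice with the dual lattice $\Lambda^*\subset\fa$. Fix $\Psi\in\C\setminus\QQ$, and write $q^x=e^{\pi i\Psi x}$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Define
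$$\ex:\fh^*\to H,\qquad e^\mu(\ex\lambda)=q^{2(\mu,\lambda)}.$$
Its kernel is $\Psi^{-1}\Lambda^*$.

Let $U$ be the quantum group, with $\Delta F_i=F_i\ot K_{-\alpha_i}+1\ot F_i$. All $U$-modules are graded by weights in $\fh^*$. We write $|v|$ for the weight of $v$, so that $K_\mu v=q^{(\mu,|v|)}v$. The ribbon category $\Rep_qG$ consists of the finite dimensional modules with weights in $\Lambda$, and its simple objects are denoted $V_\nu$. The Verma module $M(\lambda)$ is generated by a vector $v_\lambda$ of weight $\lambda-\rho$.

\subsection{Traces}
We always adjoin direct sums and summands to linear categories, and a \emph{module} over such a category is a linear functor from its opposite to vector spaces. Tensor products are often written by juxtaposition.

\begin{defn}[see \cite{BPW}]
Let $\mathcal M$ be a bimodule category over a linear monoidal category $\mathcal B$. The \emph{trace} $\Tr_{\mathcal B}(\mathcal M)$ has an object $[P]$ for each $P\in\mathcal M$. Morphisms $[P]\to[P']$ are spanned by symbols $[B,\phi]$, with $B\in\mathcal B$ and $\phi:BP\to P'B$. These are linear in $\phi$ and satisfy
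$$[B,(1\ot f)\psi]=[B',\psi(f\ot1)]\qquad\text{for }f:B'\to B,\quad \psi:BP\to P'B'.$$
Composition is $[B',\phi'][B,\phi]=[B'B,(\phi'\ot1)(1\ot\phi)]$. We put $\Tr(\mathcal B)=\Tr_{\mathcal B}(\mathcal B)$.
\end{defn}

The same definition applies to a bicategory, with $P$ running over the $1$-endomorphisms.

\begin{lemma}\label{morita}
Consider a linear bicategory with two objects, in which the $1$-morphisms going in one of the two directions have duals. Suppose that the identity of each object is a summand of a sum of composites passing through the other. Then the two monoidal categories of endomorphisms have equivalent traces. The same holds for traces twisted by an automorphism.
\end{lemma}
\begin{proof}
If $P'$ has a dual, then $[P',\id]:[PP']\to[P'P]$ is invertible, with inverse $[P'^\vee,\mathrm{coev}\circ\mathrm{ev}]$. Both traces are full subcategories of the trace of the bicategory. If $1$ is a summand of $\bigoplus P_iP_i'$, then $[D]$ is a summand of $\bigoplus[DP_iP'_i]\cong\bigoplus[P'_iDP_i]$.
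\end{proof}

\subsection{Quantum $D$-modules}
Let $\cO_q(G)=\bigoplus_\nu V_\nu^*\ot V_\nu$ be the reflection equation algebra. The monoidal category $\cH=\cH_G$ has the objects of $\Rep_qG$, and
$$\cH(V,V')=\Hom_U(V,V'\ot\cO_q(G)).$$
It is the skein category of the annulus, with the product given by nesting. It acts on category $\cO$ by $M\mapsto V\ot M$, the algebra $\cO_q(G)$ acting on $M$ by a double braiding followed by evaluation. We use the double braiding which sends $x\ot v_\lambda$ to $q^{2(|x|,\lambda-\rho)}x\ot v_\lambda$ plus terms of lower weight in $M(\lambda)$. The Harish-Chandra isomorphism reads $\cH(1,1)=\cO(H)^W$, where $f$ acts on $M(\lambda)$ by $f(\ex\lambda)$.

By \cite{BZBJ,Co}, $\cC_G$ is the category of modules over the skein category of the torus. Cutting the torus along a circle and applying the gluing formula \cite[Theorem 2.5]{GJS} gives
$$\cC_G\simeq\Tr(\cH)\text{-mod}.$$
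The value of $M$ on $[V]$ is the multiplicity space $\Hom_U(V,M)$. As in \cite{GJV1}, we call $M$ \emph{admissible}, or a \emph{$q$-character sheaf}, if $\cO(H)^W$ acts locally finitely on these spaces. We say that $M$ has \emph{finite multiplicities} if they are all finite dimensional.

We shall also use the \emph{classical case}. Here $\cH$ is the category of bimodules $V\ot U(\mathfrak g)$, and $\cH(1,1)=\C[\fh^*]^W$. If $\sigma$ is a pinned automorphism of $G$ of finite order, then modules over $\Tr_\cH(\cH\sigma)$ are $G$-equivariant $D$-modules on the coset $G\sigma$ (compare \cite{BZGN}). Indeed, such a module is a Harish-Chandra bimodule with a half-braiding. On $\Rep G$ the half-braiding is an action of $\cO(G\sigma)$, and its naturality on the rest of $\cH$ is the Leibniz rule. For $\sigma=1$, the simple admissible modules are the character sheaves \cite{Gi}.

\subsection{Soergel bimodules for finite Weyl groups}
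Let $(W',S')$ be a finite Weyl group, acting as a reflection group on a complex vector space, and let $\hat R$ be the ring of formal functions at the origin. Put $\hat B_s=\hat R\ot_{\hat R^s}\hat R$, and let $\hat B_{\ul v}$ be the product of these along a word $\ul v$. Soergel bimodules are the summands of sums of such products. Let $\hat R_v$ be the bimodule of functions on the graph of $v$. We use the following facts, which are completions of their graded versions.
\begin{enumerate}
\item[(S1)] If $vs>v$ and $C$ is a Soergel bimodule, then $\Hom(C,-)$ is exact on the sequence $0\to\hat R_v\to\hat R_v\hat B_s\to\hat R_{vs}\to0$. This follows by comparing graded ranks in Soergel's Hom formula \cite[Theorem 5.15]{So}.
\item[(S2)] Choose a reduced word $\ul x$ for each $x\in W'$. Every map $\hat B_{\ul v}\to\hat B_{\ul v'}$ is a sum of maps factoring through bimodules $\hat B_{\ul x}$, with $x$ expressed by a subword of $\ul v$ and by a subword of $\ul v'$. This follows from the double leaves basis \cite{Lib,EW}.
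\item[(S3)] There are $|W'|$ indecomposable Soergel bimodules, and $\hat R\ot_{\hat R^{W'}}\hat R$ is one of them \cite{So}.
\end{enumerate}

\begin{defn}
Let $m$ be an automorphism of the Dynkin diagram of $W'$. Using the reflection representation, let $T(W'm)$ be the trace, over Soergel bimodules, of the category generated by the bimodules $\hat B_{\ul v}\hat R_m$. The object $[\hat B_{\ul v}\hat R_m]$ is \emph{parabolic} if the letters of $\ul v$ lie in a proper $m$-stable subset of $S'$. Let $\Cusp(W'm)$ be the set of simple $T(W'm)$-modules which vanish on all parabolic objects.
\end{defn}

This set is finite, and it has one element when $W'$ is trivial. We shall see in Section 6 that it is the set of Lusztig's unipotent cuspidal character sheaves of type $(W',m)$.

\subsection{Cuspidal data}
The group $\tW=\Lambda\rtimes W$ acts on $\fa$ and $\fh^*$ by affine maps, and on $H$ through $\ex$. Stabilizers of points of $H$ are finite, since $q$ is not a root of unity. Let $s_{\alpha,k}$ be the reflection in the hyperplane $\langle x,\alpha^\vee\rangle=k$.

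For an irreducible closed subset $Y\subset H$, let $W_Y$ be the group generated by those $s_{\alpha,k}$ for which
$$e^\alpha=q^{k(\alpha,\alpha)}\quad\text{on }Y.$$
It fixes $Y$ pointwise. Let $C_Y\subset\fa$ be its chamber containing the fundamental alcove, and let $S_Y$ be the corresponding set of simple reflections. Call $\gamma\in\tW$ \emph{$Y$-minimal} if $\gamma C_Y=C_{\gamma Y}$. Each coset $\gamma W_Y$ contains exactly one minimal element, and minimal elements form a groupoid.

\begin{defn}
A \emph{cuspidal datum} is a triple $\bc=(Y,m,c)$, where $m$ is $Y$-minimal, $Y$ is a connected component of the fixed locus of $\langle W_Y,m\rangle$, and $c\in\Cusp(W_Ym)$. Minimal elements transport cuspidal data by conjugation. We write $N_\bc$ for the group of $Y$-minimal elements which preserve $\bc$.
\end{defn}

Thus $Y$ is a coset of a subtorus $A$, which is the connected center of the Levi subgroup $L=Z_G(A)$. Since $W_Y$ permutes its chambers simply transitively, any other choice of chambers gives the same conjugacy classes of data and the same groups acting on $Y$.

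\section{Statement of Results}

\begin{thm}\label{main}
Let $G$ be any connected reductive group, and let $\Psi\notin\QQ$. There are finitely many conjugacy classes of cuspidal data, and there is an equivalence
$$\cC_G\;\simeq\;\bigoplus_{\bc=(Y,m,c)}\big(\cO(Y)\rtimes N_\bc\big)\text{\rm-mod},$$
the sum being taken over these classes. Admissible modules correspond to modules on which the algebras $\cO(Y)$ act locally finitely.
\end{thm}

The datum with $Y=H$ contributes $D_q(H)\rtimes W$. We call a simple module \emph{cuspidal} if it lies in a summand with $\dim Y=0$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] The algebra $\cO(Y)\rtimes N_\bc$ is Morita equivalent to a smash product of $D_q(Z(L)^\circ)$ with a twisted group algebra of a finite group.
\item[(b)] It is a finite product of simple Noetherian algebras. The factors correspond to the $N_\bc$-orbits of irreducible representations of the finite group $N_\bc^0=\ker(N_\bc\to\mathrm{Aut}\,Y)$, and each of them has the form described in {\rm(a)}.
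\item[(c)] A simple module $M$ is cuspidal if and only if all the representations $F_{n,V}(M)$ are finite dimensional. There are finitely many such modules, and they are projective and injective.
\item[(d)] The dimension of the $G$-skein module of $T^3$ is the sum over $\bc$ of the number of $N_\bc$-orbits of pairs $(n,Y')$, where $n\in N_\bc$ and $Y'$ is a component of $Y^n$.
\end{enumerate}
\end{corollary}

Let $G^\vee$ be the Langlands dual group. Its character lattice is $\Lambda^*$, which we equip with the same form; this absorbs the lacing number.

\begin{thm}\label{duality}
The complex analytic stacks $\bigsqcup_\bc[Y/N_\bc]$ attached to $(G,\Psi)$ and to $(G^\vee,-1/\Psi)$ are isomorphic. Consequently the two categories of $q$-character sheaves are equivalent, and the blocks of $\cC_G$ and $\cC_{G^\vee}$ are in bijection, as are their cuspidal modules.
\end{thm}

The category of admissible modules is a direct sum over the orbits $\tW\chi\subset H$ of generalized eigenvalues. Choose a complement to the divisible subgroup $q^\QQ\subset\C^\times$. Then every $\chi\in H$ is uniquely of the form $s\cdot\ex\lambda$, where $\lambda\in\Lambda\ot\QQ$ and all $e^\mu(s)$ lie in the complement.

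\begin{thm}\label{jordan}
Suppose that the derived group of $G$ is simply connected, and let $G_s$ be the centralizer of $s$. The category of $q$-character sheaves with eigenvalues in $\tW\chi$ is equivalent to the category of admissible equivariant $D$-modules on $G_s$ with infinitesimal characters in $\lambda+\Lambda$. If $G$ is semisimple, the cuspidal modules in $\cC_G$ correspond bijectively to conjugacy classes of pairs $(s,C)$, where $G_s$ is semisimple and $C$ is a cuspidal character sheaf on $G_s$.
\end{thm}

\section{Soergel Bimodules on a Torus}

\subsection{The category $\cS$}
Choose a finite cover $\tilde G\to G$ whose derived group is simply connected, and let $\Pi$ be its kernel. Let $X$ be the maximal torus of $\tilde G$, and put $R=\cO(X)$ and $\Gamma=\tW\times\Pi$. The group $\Gamma$ acts faithfully on $X$, and it acts on $\fa$ through $\tW$. We have $\Gamma=W_a\rtimes\Omega$, where $W_a=Q\rtimes W$ has simple reflections $S$, and $\Omega\cong\Lambda/Q\times\Pi$.

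The torus $X$ has the following standard properties. The fixed locus of $s_{\alpha,k}$ is exactly the hypersurface $e^\alpha=q^{k(\alpha,\alpha)}$, and no other nontrivial element of $W_a$ fixes a hypersurface pointwise. Stabilizers in $W$ are generated by reflections \cite{St}. For a reflection $s$, the extension $R^s\subset R$ is free of rank two and Frobenius.

Since $\Pi$ acts freely, the cuspidal data for $\Gamma$ acting on $X$ have the same conjugacy classes as those for $\tW$ acting on $H$, and the skew group algebras are Morita equivalent. We work on $X$ until Section 8.

For $x\in\Gamma$ let $R_x$ be the bimodule $Rx\subset R\rtimes\Gamma$. For $s\in S$ the bimodule $B_s=R\ot_{R^s}R$ is self-dual, and there is an exact sequence $0\to R\to B_s\to R_s\to0$. A word $\ul x=s_1\cdots s_k\omega$, with $\omega\in\Omega$, gives a \emph{Bott--Samelson bimodule} $B_{\ul x}=B_{s_1}\cdots B_{s_k}R_\omega$. Let $\cS$ be the rigid monoidal category which these generate. Generically $B_{\ul x}$ is a sum of bimodules $R_y$. The elements $y$ which occur form its \emph{support}, a finite lower set for the Bruhat order.

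A \emph{parabolic pair} $(J,\omega)$ consists of a subset $J\subset S$ generating a finite group $W_J$, and an element $\omega\in\Omega$ of finite order which preserves $J$. Let $E(J,\omega)\subset\fa$ be the fixed space of $W_J$ and $\omega$. It meets the open facet of type $J$, so its pointwise stabilizer in $W_a$ is $W_J$. Let $\cS_J$ be generated by the $B_s$ with $s\in J$, and put
$$T(J,\omega)=\Tr_{\cS_J}(\cS_JR_\omega).$$
This category is linear over $R^{W_J}$. It has an additive generator, and its Hom spaces are finitely generated over $R^{W_J}$.

Everything in Sections 4 and 5 applies also in the classical case, with $X=\fh^*$ and $\Gamma=\tW$.

\subsection{Completion}
Let $(\Gamma',\cS',\omega)$ be one of the following.
\begin{enumerate}
\item[(i)] $(\Gamma,\cS,1)$, or $(\Gamma,\cS,\sigma)$ in the classical case. Here we put $A=1$.
\item[(ii)] $(W_J,\cS_J,\omega)$ for a parabolic pair. Here $A$ may be any subtorus fixed by the linear parts of $W_J$ and $\omega$.
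\end{enumerate}
Let $Y$ be a coset of $A$, and let $\hat R_Y$ be the completion of $R$ along $Y$. In this subsection $W_Y$, $C_Y$, $S_Y$ and minimality are defined using only the reflections in $\Gamma'$. For $B\in\cS'R_\omega$ we have $B\ot_R\hat R_Y=\bigoplus_{Y'}{}_{Y'}B_Y$, where ${}_{Y'}B_Y$ is an $(\hat R_{Y'},\hat R_Y)$-bimodule.

These completions are flat and jointly faithful, and they commute with $\Hom$. So we may test locally whether a map is a sum of maps factoring through given bimodules. In particular we may test locally whether a bimodule is a summand of a sum of given ones.

\begin{lemma}\label{local}
If $B$ is Bott--Samelson, then ${}_{Y'}B_Y$ is a sum of bimodules $\hat R_m\hat B_{\ul v}$, where $m$ is minimal, $mY=Y'$, and $\ul v$ is a word in $S_Y$. If $\ul x$ is a reduced word for $mv$, with $m$ minimal and $v\in W_Y$, then $B_{\ul x}\ot\hat R_Y$ has a summand $\hat R_m\hat B_{\ul v}$ with $\ul v$ a reduced word for $v$. Every $\hat R_m\hat B_{\ul v}$ occurs as a summand of some ${}_{Y'}B_Y$.
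\end{lemma}
\begin{proof}
Let $s$ be a simple reflection. If $s$ fixes $Y$ pointwise, then $s\in S_Y$ and $B_s$ completes to $\hat B_s$. Otherwise $s$ has no fixed point on $Y$, it is minimal, and $B_s$ completes to $\hat R\oplus\hat R_s$. Minimal elements conjugate $S_Y$ to $S_{mY}$, so the first claim follows by induction.

For the second claim, choose the summand $\hat B_s$ or $\hat R_s$ at each step. A factor $\hat B_s$ appears once for each wall of $W_Y$ crossed by a minimal gallery, so the resulting word is reduced. In particular all $\hat R_m$ occur.

Finally, let $t\in S_Y$. Choose an alcove (in case (ii), a $W_J$-chamber) inside $C_Y$ which is adjacent to the wall of $t$. This gives a minimal $m$ for which $mtm^{-1}$ is simple, so $\hat B_t$ occurs.
\end{proof}

\begin{lemma}\label{move}
Let $m\in\Gamma'\omega$ be minimal and fix $Y$ pointwise. Let $I\subset S_Y$ be $m$-stable, and let $E'\subset\fa$ be the fixed space of $W_I$ and $m$. Then there are a minimal $\gamma\in\Gamma'$ and a parabolic pair $(K,\omega')$ such that
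$$\gamma W_I\gamma^{-1}\subset W_K,\qquad \gamma m\gamma^{-1}\in W_K\omega',\qquad\gamma E'=E(K,\omega').$$
In case {\rm(ii)} we have $K\subset J$ and $\omega'=\omega$.
\end{lemma}
\begin{proof}
The element $m$ has finite order and preserves the face of $C_Y$ of type $I$. Hence $E'\cap\overline{C_Y}$ has interior points in $E'$. Choose a general one, $p$. Choose an alcove (in case (ii), a $W_J$-chamber) inside $C_Y$ whose closure contains $p$, and let $\gamma\in\Gamma'\cap W_a$ carry it to the fundamental one. The stabilizer of $\gamma p$ in $\Gamma'\cap W_a$ is a standard parabolic subgroup $W_K$. The length zero part $\omega'$ of $\gamma m\gamma^{-1}$ also fixes $\gamma p$. Since $p$ is general, $W_K$ and $\omega'$ fix all of $\gamma E'$.
\end{proof}

Fix an orbit $\fo$ of cosets. The bimodules of Lemma \ref{local} form a bicategory with set of objects $\fo$. Let $\hat T_\fo$ be its $\omega$-twisted trace. Its objects are generated by the $[P]$ with $P=\hat B_{\ul v}\hat R_m$, where $m\in\Gamma'\omega$ is minimal and $mY=Y$. There are no maps between bimodules belonging to different minimal elements, so
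\begin{equation}\label{crossed}
\Hom_{\hat T_\fo}([P],[P'])=\bigoplus_\gamma\Hom_{\hat T_{Y',m'}}([{}^\gamma P],[P']).
\end{equation}
Here $\gamma\in\Gamma'$ runs over the minimal elements carrying $(Y,m)$ to $(Y',m')$, and $\hat T_{Y,m}$ is the $m$-twisted trace of Soergel bimodules for $W_Y$ over $\hat R_Y$.

Using $\ex$, the formal neighborhood of $Y$ is the product of $Y$, the formal reflection representation of $W_Y$, and a formal vector space $\mathfrak n$ fixed by $W_Y$. The twisted trace of a ring of functions is the ring of functions on the fixed locus. Therefore $\hat T_{Y,m}=0$ unless $m$ fixes $Y$ pointwise, in which case
\begin{equation}\label{product}
\hat T_{Y,m}=T(W_Ym)\,\hat\ot\,\cO(Y\times\mathfrak n^m).
\end{equation}

In $\Tr_{\cS'}(\cS'R_\omega)$, left and right multiplication by $R$ on $P$ define the same action on $[P]$. Each Hom space is thus an $R$-bimodule. It is a union of sub-bimodules which are finitely generated on either side, so it can be completed as above.

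\begin{prop}\label{loc}
There is a functor $\Loc_\fo$ which sends $[P]$ to the formal sum $\bigoplus_{Y\in\fo}[{}_YP_Y]$ of objects of $\hat T_\fo$. It induces isomorphisms
$${}_{Y'}\Hom([P],[P'])_Y\cong\Hom_{\hat T_\fo}([{}_YP_Y],[{}_{Y'}P'_{Y'}]).$$
In case {\rm(i)}, modules on which $R$ acts locally finitely with eigenvalues in $\fo$ are therefore equivalent to locally nilpotent $\hat T_\fo$-modules $\hat M$, by the rule $M[P]=\bigoplus_{\chi\in\fo}\hat M[{}_\chi P_\chi]$.
\end{prop}
\begin{proof}
We send $[B,\phi]$ to the matrix whose $(Y',Y)$ entry is the class of the component
$${}_{Y'}B_Y\;{}_YP_Y\longrightarrow{}_{Y'}P'_{Y'}\;{}_{Y'}B_Y$$
of $\phi$. This respects composition, because the class of a map on a direct sum is the sum of the classes of its diagonal blocks.

The space $\Hom(BP,P'B)$ has two outer and two middle actions of $R$. After completion it splits into pieces indexed by four cosets. The relations coming from $R\ot R\to\End(B)$ identify the middle action on $BP$ with the right outer action, and the middle action on $P'B$ with the left one. So only the displayed pieces survive. The remaining relations are those of $\hat T_\fo$, since by Lemma \ref{local} every local bimodule is a summand of a completed one.
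\end{proof}

\begin{lemma}\label{finite}
In case {\rm(i)}, let $\hat M$ have finite length. Then all the spaces $M[P]$ are finite dimensional if and only if $\hat M[\hat B_{\ul v}\hat R_m]=0$ whenever $m$ and the letters of $\ul v$ fix a common line in $\fa$ pointwise.
\end{lemma}
\begin{proof}
Assume the vanishing, and let $P$ be Bott--Samelson. Suppose that a summand $\hat B_{\ul v}\hat R_m$ of ${}_\chi P_\chi$ contributes to $M[P]$. The support of $P$ contains $m$, and it contains $tm$ for each letter $t$ of $\ul v$. So $\chi$ is an isolated fixed point of a subset of the finite set $\supp P$. There are finitely many such $\chi$.

Conversely, suppose that the vanishing fails. By Lemmas \ref{local} and \ref{move} we may assume that $\hat M[{}_\chi P_\chi]\ne0$, where $P\in\cS_KR_{\omega'}$ and $\overline{C_\chi}\cap E(K,\omega')$ contains a rational ray. Infinitely many lattice translations along the opposite ray are $\chi$-minimal and commute with $W_K$ and $\omega'$. By \eqref{crossed}, the corresponding translates of $\chi$ all contribute to $M[P]$.
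\end{proof}

\begin{lemma}\label{global}
\begin{enumerate}
\item[(a)] If $xs>x$ and $C\in\cS$, then $\Hom(C,R_xB_s)\to\Hom(C,R_{xs})$ is surjective.
\item[(b)] Choose a reduced word $\ul x$ for each $x\in\Gamma$. Every map $C\to C'$ of Bott--Samelson bimodules is a sum of maps factoring through bimodules $B_{\ul x}$ with $x\in\supp C\cap\supp C'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Complete at a point $\chi$. If $s\chi\neq\chi$, then the map in (a) splits. Otherwise write $x=mv$, with $m$ minimal and $v\in W_\chi$. Then $vs>v$, and (S1) applies. Part (b) follows from (S2) and the first two claims of Lemma \ref{local}.
\end{proof}

\section{The Kostant Functor}

The purpose of this section is to prove the following.

\begin{prop}\label{bridge}
There is an equivalence $\Tr(\cH_G)\simeq\Tr(\cS)$. It matches admissible modules with modules on which $R$ acts locally finitely, and it preserves orbits of eigenvalues. In the classical case there are also equivalences $\Tr_\cH(\cH\sigma)\simeq\Tr_\cS(\cS R_\sigma)$ with the same properties.
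\end{prop}

Until Subsection \ref{general} we assume that $G=\tilde G$.

\subsection{Verma modules}
The next lemma is due to Kostant and Duflo in the classical case, and to Joseph and Letzter \cite{JL} when $q$ is an indeterminate. We run their argument, in the form given by Baumann \cite{Ba}, to check that it covers our $q$.

\begin{lemma}\label{JL}
The $R^W$-module $\cH(V,V')$ is free of rank $\dim\Hom_H(V,V')$. For every $\lambda$, its fiber at $\ex\lambda$ injects into $\Hom_U(V\ot M(\lambda),V'\ot M(\lambda))$.
\end{lemma}
\begin{proof}
By duality it suffices to treat $\cH(1,V)$. Write $V[\mu]$ for the weight spaces of $V$. For $\phi\in\cH(1,V)$, let $\langle\phi\rangle(\lambda)\in V[0]$ be the coefficient of $v_\lambda$ in $\phi(v_\lambda)$.

If $\phi$ lies in the summand indexed by $V_\nu$, then $\langle\phi\rangle=\sum e^\mu\phi_\mu$, summed over the weights of $V_\nu$. The leading coefficient $\phi_\nu$ identifies this summand with the space of $v\in V[0]$ killed by all $E_i^{\langle\nu,\alpha_i^\vee\rangle+1}$. The dual canonical basis of $V[0]$ is compatible with all these subspaces. For each basis vector $b$, choose $\nu_b$ with the smallest possible pairings with the simple coroots, and choose $\phi_b$ with leading term $e^{\nu_b}b$. Comparison of leading terms shows that the $\phi_b$ form a basis over $R^W$.

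The determinant $\delta\in R$ of the $\langle\phi_b\rangle$ is nonzero. Its exponents lie in the convex hull of $W\cdot\sum\nu_b$, and
$$\textstyle\big\langle\sum_b\nu_b,\alpha_i^\vee\big\rangle=\sum_{n>0}\dim V[n\alpha_i].$$
Let $\alpha>0$ and $n>0$, and let $\lambda$ be very general on a component of the hypersurface $e^\alpha=q^{n(\alpha,\alpha)}$. The only other Verma module in $\lambda+Q$ with the same central character is $M(\lambda-n\alpha)$. By the Shapovalov determinant \cite{DK}, it embeds in $M(\lambda)$. Let $L$ be the quotient. Since $M(\lambda)$ is projective, a character computation gives
$$\dim\Hom(L,V\ot L)\le\dim\Hom(M(\lambda),V\ot L)=\dim V[0]-\dim V[n\alpha].$$
Hence $\delta$ is divisible by $\prod_{\alpha,n>0}(e^\alpha-q^{n(\alpha,\alpha)})^{\dim V[n\alpha]}$. The Newton polytope of this product is a translate of the convex hull above, so the quotient is a unit.

Thus $\delta(\ex\lambda)\neq0$ whenever $M(\lambda)$ is simple, which proves injectivity for such $\lambda$. Every Verma module contains a simple one, so injectivity holds in general.
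\end{proof}

\subsection{Whittaker coinvariants}
Choose a rational endomorphism $\tau$ of $\fa$ such that $\tau+\tau^*=1$, $\tau\alpha_i\in\Lambda$, and $(\tau\alpha_i,\alpha_j)=0$ for $j>i$. This is possible because $\Lambda$ surjects onto the weight lattice of the derived group. Following Sevostyanov \cite{Se}, put $f_i=F_iK_{\tau^*\alpha_i}$. The Serre relations become
$$\sum_k(-1)^k\binom nk_{q_i}q_i^{\pm k(n-1)}f_i^kf_jf_i^{n-k}=0,\qquad n=1-a_{ij},$$
and these hold at $f_i=f_j=1$. Define $\VV(M)=M/\sum_i(f_i-1)M$. In the classical case put $f_i=F_i$.

\begin{prop}\label{kappa}
There is a fully faithful monoidal functor $\kappa$ from $\cH$ to $R^W$-bimodules, such that $\kappa(V)$ is projective as a right module and its fiber at $\ex\lambda$ is naturally $\VV(V\ot M(\lambda))$.
\end{prop}
\begin{proof}
In the classical case the monoidal functor is Kostant--Whittaker reduction \cite{Ko,BF}. It commutes with pinned automorphisms, and Step 4 below applies to it unchanged. We construct the quantum version.

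\emph{Step 1: a family over $X$.} For weight vectors $v\in V$ and $u\in M$, put $v\odot u=q^{-(\tau|v|,|u|)}v\ot u$. Then
\begin{equation}\label{fi}
f_i(v\odot u)=q^{-2(\tau\alpha_i,|u|)}f_iv\odot u+v\odot f_iu.
\end{equation}
So $V\ot M(\lambda)$ is free over the algebra generated by the $f_i$, on the vectors $v\odot v_\lambda$. This identifies $\VV(V\ot M(\lambda))$ with $V$. Morphisms of $\cH$ then act by matrices whose entries are combinations of functions $q^{2(\mu,\lambda)}$ with $\mu$ rational.

Suppose that $z=\ex y$ is central, and let $\C_y$ be the one-dimensional module of weight $y$. The map
$$\iota_y:M\to M\ot\C_y,\qquad u\mapsto q^{(\tau|u|,y)}u\ot1,$$
commutes with the $f_i$. It intertwines $z(\phi)$ with $\phi$, where $z$ acts on the $V_\nu$-summand of $\cH(V,V')$ by $e^\nu(z)$. Relative to its action on $\VV(M(\lambda))=\C$, it maps $\VV(V\ot M(\lambda))$ to $\VV(V\ot M(\lambda+y))$ by the operator
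$$\xi_y:v\mapsto q^{2(\tau|v|,y)}v.$$
If $z=1$, then $\xi_y$ is a scalar on each $Q$-coset of weights, because $\tau Q\subset\Lambda$. This scalar is multiplicative in the coset. Hence our matrices are invariant under $\ker(\ex)$, and they have entries in $R$.

\emph{Step 2: descent to $X/W$.} Put $a_i(\lambda)=q^{-2(\tau\alpha_i,\lambda-\rho)}$, an element of $R$. Let $\varepsilon_i(x)$ be the power series with $\varepsilon_i(0)=1$ and $\varepsilon_i(x)=(1-x)\varepsilon_i(q_i^2x)$. Let $\lambda-\rho$ be dominant integral, and put $n=\langle\lambda,\alpha_i^\vee\rangle$. By \eqref{fi}, the embedding $M(s_i\lambda)\to M(\lambda)$ given by $v_{s_i\lambda}\mapsto f_i^nv_\lambda$ induces on $V$ the operator
$$\prod_{k=0}^{n-1}\big(1-a_i(\lambda)q_i^{2k}f_i\big)=\varepsilon_i\big(a_i(\lambda)f_i\big)\,\varepsilon_i\big(a_i(s_i\lambda)f_i\big)^{-1}.$$
The right side has entries in $R$, since $f_i$ is nilpotent on $V$. It defines a semilinear involution of $V\ot R$.

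These involutions satisfy the braid relations. Indeed, the two composite embeddings of Verma modules are proportional, both induce the identity on $\VV=\C$, and the weights in question are Zariski dense. For the same reason they commute with the morphisms of $\cH$. Each reflection acts trivially on the fibers over its fixed locus, and stabilizers are generated by reflections. So $V\ot R$ descends to the projective $R^W$-module $\kappa(V)=(V\ot R)^W$. The left action of $R^W$ is the action of $\cH(1,1)$ on $V\ot M(\lambda)$.

\emph{Step 3: products.} An element $k\in\kappa(V)$ gives maps $k_M:\VV(M)\to\VV(V\ot M)$ for each Verma module $M$, and hence for direct sums of Verma modules with no maps between non-isomorphic summands. For general $\lambda$, the module $M=V'\ot M(\lambda)$ is such a sum. For $k'\in\kappa(V')$ we put
$$(k*k')(\lambda)=k_M(k'(\lambda)).$$
This is rational in exponentials of $\lambda$, and it is invariant under $\ker(\ex)$ by Step 1. It is $W$-invariant, because for very dominant integral $\lambda$ the map $V'\ot M(s_i\lambda)\to V'\ot M(\lambda)$ is a sum of the embeddings used in Step 2.

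We claim that $k*k'$ has no poles. We may assume that $V'$ is simple. A pole can occur only along the fixed locus of some $s_{\alpha,n}$, and by $W$-invariance we may take $\alpha=\alpha_i$. Work over the completed local ring at a very general point of this locus. Two Verma subquotients of $M$ have the same central character only if their highest weights differ by a multiple of $\alpha_i$. So $M$ is parabolically induced from a module $M_0$ over the Levi subalgebra of $\alpha_i$, and $\VV(M)=M_0/(f_i-1)M_0$.

Since $k$ is $s_i$-invariant, we can write $k=\sum_j\varepsilon_i(a_if_i)v_j\ot r_j$ with $r_j\in R^{s_i}$. The $r_j$ act on $M_0$ through the center of the Levi subalgebra. By \eqref{fi} and the functional equation of $\varepsilon_i$, the formula
$$u\longmapsto\sum_j\varepsilon_i\big(q^{-2(\tau\alpha_i,|u|)}f_i\big)v_j\odot r_ju\qquad(u\in M_0)$$
defines a map $\VV(M)\to\VV(V\ot M)$. This map is natural in $M_0$, and it agrees with $k$ on Verma modules. So it equals $k_M$ over the fraction field, and it is visibly regular. This proves the claim.

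The product $\kappa(V)\ot_{R^W}\kappa(V')\to\kappa(V\ot V')$ is natural and associative by construction. After extension of scalars to $R$, it respects the filtrations induced by a Verma flag of $V'\ot M(\lambda)$, and it is an isomorphism on the subquotients. Hence it is an isomorphism.

\emph{Step 4: full faithfulness.} By duality it suffices to treat $\cH(V,1)$. Every maximal ideal of $R^W$ is the central character of a simple Verma module $M$. By Lemma \ref{JL}, a nonzero element of the fiber of $\cH(V,1)$ gives a nonzero map $V\ot M\to M$. This map is surjective, so it remains nonzero after applying $\VV$. Thus $\cH(V,1)$ is a direct summand of the dual of the right module $\kappa(V)$.

The bimodule maps $\kappa(V)\to R^W$ form a submodule of this dual which contains $\cH(V,1)$. Its rank is $\dim V[0]$, since generically $V\ot M(\lambda)$ is the sum of the $M(\lambda+\mu)$ over the weights $\mu$ of $V$. By Lemma \ref{JL} the two modules have the same rank, so they coincide.
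\end{proof}

\subsection{The image of $\kappa$}

\begin{prop}\label{image}
Up to sums and summands, the bimodules $\kappa(V)$ are exactly the restrictions to $R^W$ of the objects of $\cS$.
\end{prop}
\begin{proof}
We argue locally, as in \cite{BG}. Fix $\chi$, with stabilizer $\Gamma_\chi$, and put $\hat R=\hat R_\chi$. Each point of $X/W$ under the orbit $\Gamma\chi$ is the image of a translate $\chi-p$, with $p\in\Lambda\cap\overline{C_\chi}$. Translation identifies the completion of $R^W$ at this point with the ring $\hat R^p$ of invariants of the stabilizer of $p$ in $\Gamma_\chi$. This stabilizer is a standard parabolic subgroup of $W_\chi$.

By Lemma \ref{local}, the completed restrictions of objects of $\cS$ are, up to sums and summands, the restrictions to $(\hat R^{p'},\hat R^p)$ of the bimodules $\hat B_{\ul v}\hat R_m$ with $m\in\Gamma_\chi$ minimal. Write $\kappa(V)_{p',p}$ for the corresponding completion of $\kappa(V)$. Generically it is a sum of graphs of elements $\gamma\in\Gamma_\chi$, taken modulo the stabilizer of $p'$, with multiplicities $\dim V[p-\gamma^{-1}p']$.

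Fix $p$ in the interior of $C_\chi$, so that $\hat R^p=\hat R$. Given $p'$, let $V$ be simple with extremal weight $p-p'$. For $\gamma\in W_\chi$, the vector $p-\gamma^{-1}p'$ is longer than $p-p'$ unless $\gamma$ fixes $p'$. So the elements of $W_\chi$ contribute only the graph of the identity, with multiplicity one. All other $\gamma$ which occur lie in $W_a\setminus W_\chi$, so their graphs meet this one in codimension at least two. Since $\kappa(V)_{p',p}$ is free over $\hat R$, the generic projector onto the graph of the identity is regular.

Thus $\hat R$, viewed as an $(\hat R^{p'},\hat R)$-bimodule, is a summand of $\kappa(V)_{p',p}$. Its dual is a summand of $\kappa(V^*)_{p,p'}$. Every face of $C_\chi$ of codimension one contains lattice points in its interior, since the coroots are primitive. Composing these bimodules therefore gives all $\hat B_t$ with $t\in S_\chi$. Taking $p'=mp$ gives $\hat R_m$. Composing once more gives all the restrictions. This proves one inclusion.

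For the other, every component of $\kappa(V)$ is a summand of the restriction of a $(p,p)$-component of some $\kappa(V')$, by what we have just shown. By (S3), we have already found $|\Gamma_\chi|$ indecomposable summands of $(p,p)$-components. So it suffices to show that there are no more.

Choose $\lambda$ with the central character of $\chi-p$, maximal among such weights in $\lambda+Q$. Then $M(\lambda)$ is projective, and $\dim\Hom(M(\lambda),V\ot M(\lambda))=\dim V[0]$. So the injections of Lemma \ref{JL} are bijections. By lifting of idempotents, evaluation on $M(\lambda)$ sends distinct indecomposable summands to distinct indecomposable projectives with this central character. There are at most $|\Gamma_\chi|$ of these, one for each weight in $\lambda+\Lambda$ with this central character.
\end{proof}

\subsection{Proof of Proposition \ref{bridge}}\label{general}
Now let $G$ be arbitrary. Consider the bicategory with objects $R$ and $R^W$ whose $1$-morphisms are the summands of restrictions of objects of $\cS$. It is closed under composition, since $R\ot_{R^W}R\in\cS$ by (S3) and Lemma \ref{local}. The $(R^W,R)$-bimodules have duals, and $R^W$ is a summand of $R$.

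For each $\chi$ there is a minimal $m\in W_a$ such that $m\chi$ has trivial stabilizer in $W$. Then $\hat R_\chi=\hat R_{m^{-1}}\ot_{R^W}\hat R_m$ is locally a summand of a composite through $R^W$. So Lemma \ref{morita} gives $\Tr(\cS)\simeq\Tr(\cS^{\rm sph})$, where $\cS^{\rm sph}$ is the category of endomorphisms of $R^W$. The same applies to the $\sigma$-twisted traces.

Let $\cH'\subset\cH_{\tilde G}$ be the full subcategory on the objects of $\Rep_qG$. Proposition \ref{image} for $\tilde G$ respects the gradings by weights modulo $Q$, which can be read off from supports. So $\kappa$ identifies $\cH'$ with the part of $\cS^{\rm sph}$ of degree $\Lambda/Q\subset\Omega$. In the classical case, or if $\Pi=1$, we have $\cH'=\cH_G$ and the equivalence is proved.

In general, $\cH_G$ has the objects of $\cH'$ and the $\Pi$-invariant morphisms. It generates the category of $\Pi$-equivariant objects of $\cH'$. Indeed, every equivariant object is a summand of a sum of objects $V\ot\zeta$, with $\zeta$ a character of $\Pi$. If $\Pi$ acts on $V_\nu$ by $\zeta$, then carrying $V_\nu$ around the annulus gives an automorphism of $V_\nu^*\ot V_\nu$ of weight $\zeta$. So $1\ot\zeta$ is a summand of $V_\nu^*\ot V_\nu$.

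Equivariant objects are the same as bimodules over the separable algebra $\bigoplus_{z\in\Pi}1z$ in the crossed product $\cH'\rtimes\Pi$. Lemma \ref{morita} therefore gives $\Tr(\cH_G)\simeq\Tr(\cH'\rtimes\Pi)$.

The functor $Vz\mapsto\kappa(V)R^W_z$ is a linear equivalence $\cH'\rtimes\Pi\to\cS^{\rm sph}$. Choose lifts $y_z\in\fh^*$ of the elements $z\in\Pi$. The maps $\iota_{y_z}$ of Step 1 give isomorphisms $R^W_z\kappa(V)\cong\kappa(V)R^W_z$, which are compatible with the action of $z$ on morphisms and with the product $*$. They make the functor monoidal, up to multiplying the associator by the scalar
$$\theta(Vz,V'z',V''z'')=\xi_{y_z+y_{z'}-y_{zz'}}|_{V''}.$$
This is a $3$-cocycle on the abelian group $\Omega$, and it is symmetric in its first two arguments.

In the trace there are morphisms only between objects of the same degree $\omega$. Twisting by $\theta$ multiplies the composite of classes $[B',\phi']$ and $[B,\phi]$, with $B'$ and $B$ of degrees $b'$ and $b$, by
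$$\theta(b',b,\omega)\,\theta(b',\omega,b)^{-1}\,\theta(\omega,b',b)=\theta(b',b,\omega).$$
This is a symmetric $2$-cocycle on $\Omega$ with values in $\C^\times$, hence a coboundary. So the twist does not change the trace.

Finally, in each of these traces the Hom spaces are unions of bimodules which are finitely generated on either side over $\cO(H)^W$, $R^W$ or $R$, and supported on graphs of elements of $\Gamma$. So local finiteness, and the orbits of eigenvalues, can be tested on any generating family of objects. \qed

\section{Cuspidal Objects}

The only geometric input is the following consequence of the main theorems of \cite{Gu}. Let $L$ be a connected semisimple group, and let $\mathcal N\subset\fl$ be the nilpotent cone. \emph{The equivariant $D$-modules on $\fl$ with characteristic variety in $\mathcal N\times\mathcal N$ are those in the cuspidal blocks. They form a semisimple direct summand of the category of all equivariant $D$-modules on $\fl$.}

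\begin{prop}\label{clean}
The category $T(W'm)$ is the product of the ideal generated by the parabolic objects and a semisimple category, whose simple objects are indexed by $\Cusp(W'm)$.
\end{prop}
\begin{proof}
The Hom spaces are finite over a complete local ring, and there is an additive generator. So it suffices to show that $c\in\Cusp(W'm)$ has no extensions, in either direction, with any simple module.

Let $G'$ be a simply connected semisimple group with Weyl group $W'$, and let $\sigma$ be the pinned automorphism inducing $m$. Use the classical case of Sections 4 and 5, with $\fo$ the orbit of $0\in\fh^*$. By \eqref{crossed}, $\hat T_\fo\simeq T(W'm)$. Propositions \ref{loc} and \ref{bridge} then embed the modules of finite length over $T(W'm)$, exactly and fully faithfully, into the equivariant $D$-modules on $G'\sigma$.

Let $M$ be the simple $D$-module corresponding to $c$. By Lemma \ref{finite} it has finite multiplicities. So invariant functions act locally finitely, and $M$ is supported on a single fiber of $G'\sigma\to G'\sigma/\!/G'$. This fiber has finitely many orbits, so the characteristic variety of $M$ is a union of closures of conormal bundles to orbits. It consists of nilpotent covectors, because the center of the enveloping algebra acts locally finitely. The conormal space to an orbit is the Lie algebra of the stabilizer. Hence the orbits which occur have stabilizers with unipotent identity component.

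Let $L$ be the stabilizer of a point on the closed orbit of the fiber. It is connected and reductive \cite{St}. It is semisimple, since its center fixes a point of every orbit in the fiber. Luna's slice theorem gives an affine $L$-variety $\Sigma$ and equivariant \'etale maps
$$a:G'\times^L\Sigma\to G'\sigma,\qquad b:\Sigma\to\fl.$$
After shrinking $\Sigma$, these are isomorphisms over our fiber and over $\mathcal N$ respectively. Thus $M$ corresponds to a module $M'$ on $\fl$ supported on $\mathcal N$. Stabilizers are preserved, so the characteristic variety of $M'$ lies in $\mathcal N\times\mathcal N$. By the result quoted above, $M'$ is projective and injective.

Take a short exact sequence with $M$ at one end. Pull it back to $\Sigma$, and push it forward along the affine map $b$. The result is an exact sequence with $M'$ at one end, so it splits. Every module on $\Sigma$ is naturally a summand of its image under $b^*b_*$, because the diagonal of $\Sigma\times_\fl\Sigma$ is open and closed. So the sequence splits on $\Sigma$. Since $a$ is an isomorphism over the support of $M$, pullback along $a$ is bijective on maps from $M$ and on maps to $M$. So the original sequence splits.
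\end{proof}

The proof shows that a simple admissible module with finite multiplicities is supported on finitely many classes, and that its restriction to a slice is cuspidal. Conversely, suppose that a simple admissible module is supported on finitely many classes. In the slice, its characteristic variety consists of commuting pairs of nilpotent elements, so it has just one closed orbit, and the multiplicities are finite. Thus the simple admissible modules with finite multiplicities are the cuspidal character sheaves \cite{Lu1,Lu2}, and $\Cusp(W'm)$ consists of the unipotent ones.

From now on we regard $c\in\Cusp(W'm)$ as a simple object of the semisimple factor.

\begin{lemma}\label{equivariant}
Let $\Theta$ be the group of diagram automorphisms of $W'$ which commute with $m$ and fix the isomorphism class of $c$. Then $c$ admits a $\Theta$-equivariant structure.
\end{lemma}
\begin{proof}
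Decompose $W'$ according to the $m$-orbits of its irreducible components. Then $T(W'm)$ is a completed tensor product, $c$ is a product $\boxtimes c_i$, and $\Theta$ is a product of wreath products of the groups attached to the $c_i$. So we may assume that there is a single orbit. In that case $\Theta/\langle m\rangle$ is a subquotient of $S_3$.

The isomorphisms $[B,\id]:[\hat R_mB]\to[B\hat R_m]$ identify the action of $m$ with the identity functor, and they commute with $\Theta$. So $m$ lifts to a central element of the extension of $\Theta$ by $\C^\times$ defined by $c$. After rescaling, the lift has the same order as $m$. Our extension is therefore pulled back from $\Theta/\langle m\rangle$, whose Schur multiplier is trivial.
\end{proof}

We return to the quantum case. A cuspidal datum $(Y,m,c)$ is \emph{standard of type $(J,\omega)$} if $m\in W_J\omega$ and the fixed space of $\langle W_Y,m\rangle$ in $\fa$ is $E(J,\omega)$. In that case $W_Y\subset W_J$. By Lemma \ref{move}, applied at a general point of $Y$ with $I=S_Y$, every datum is conjugate to a standard one. There are finitely many parabolic pairs, and each has finitely many standard data. This proves the finiteness claim in Theorem \ref{main}.

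\begin{prop}\label{cuspart}
The category $T(J,\omega)$ is the product of the ideal generated by the categories $T(K,\omega)$ with $K\subsetneq J$, and a category $T^{\rm cusp}(J,\omega)$. The latter is generated by objects $P_\bc$ indexed by the standard data of type $(J,\omega)$, and
$$\Hom(P_\bc,P_{\bc'})=\bigoplus_\gamma\Hom(\gamma c,c')\ot\cO(Y),$$
with the evident composition. Here $\gamma$ runs over the minimal elements of $W_J$ with $\gamma\bc=\bc'$.
\end{prop}
\begin{proof}
Put $E=E(J,\omega)$. Use case (ii) of Section 4, taking for $A$ the subtorus in the direction of $E$. The completions of $T(J,\omega)$ over $R^{W_J}$ are the categories $\hat T_\fo$.

By Lemmas \ref{local} and \ref{move}, the ideal in question completes to the ideal generated by those $[\hat B_{\ul v}\hat R_m]$ for which $m$ and the letters of $\ul v$ fix a subspace larger than $E$. Consider its intersection with $\hat T_{Y,m}$. If $\langle W_Y,m\rangle$ fixes more than $E$, it is everything. Otherwise $\mathfrak n^m=0$ in \eqref{product}, and it is the parabolic ideal. By Proposition \ref{clean} this is a direct factor, and the complement is generated by the objects $c\ot\cO(Y)$.

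For an ideal in a finite algebra, being a direct factor is a local condition. So the ideal is a direct factor of $T(J,\omega)$. Its complement is supported on finitely many orbits $\fo$, hence equals the product of its completions along them. These are given by \eqref{crossed}.

It remains to check that, for the cosets $Y$ which contribute, the group $W_Y$ formed inside $W_J$ is the full group $W_Y$. The pointwise stabilizer of $Y$ in $\Gamma$ is finite. Its fixed space in $\fa$ lies in $E$ and has dimension at least $\dim Y=\dim E$. So it fixes $E$, and its reflections lie in $W_J$.
\end{proof}

\section{The Construction}

We now compute $\Tr(\cS)$. The objects $P_\bc$ will be regarded as objects of this category.

\begin{lemma}\label{generate}
Every object of $\Tr(\cS)$ is a summand of a finite sum of objects $P_\bc$.
\end{lemma}
\begin{proof}
By Proposition \ref{cuspart} and induction on $|J|$, it suffices to show that the images of the $T(J,\omega)$ generate. The endomorphisms of $[P]$ which factor through sums of such images form a sub-bimodule of $\End[P]$. By Proposition \ref{loc}, we may check that it contains the identity after completing at a point $\chi$.

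There $[{}_\chi P_\chi]$ is a sum of objects $[\hat B_{\ul v}\hat R_m]$. Apply Lemma \ref{move} with $I=S_\chi$. By \eqref{crossed} and Lemma \ref{local}, each of these objects is isomorphic to a summand of the completion of an object coming from some $T(K,\omega')$.
\end{proof}

\subsection{Intertwiners}
A \emph{resolution} of a bimodule $D$ is a bounded complex $F$ in $\cS$, concentrated in degrees $\le0$, with a map $F^0\to D$ such that $\Hom(C,F)\to\Hom(C,D)$ is a quasi-isomorphism for all $C\in\cS$. By duality, resolutions are preserved by tensoring on either side with objects of $\cS$.

For a reduced word $\ul x=s_1\cdots s_k\omega$, let $F_x$ be the Rouquier complex: the product of the complexes $(R\to B_{s_i})$ and of $R_\omega$, with $B_{s_i}$ in degree $0$. Then $F_x$ is a resolution of $R_x$ (compare \cite{LW}). Indeed, if $xs>x$, then $F_{xs}$ is the cone of $F_x\to F_xB_s$, so this follows by induction from Lemma \ref{global}(a). We have $F_x^0=B_{\ul x}$, and the other terms are supported strictly below $x$.

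Suppose that $D$ has a resolution $F$, and let $\psi:DP\to P'D$ with $P,P'\in\cS$. Then $\psi$ lifts to a chain map $FP\to P'F$, uniquely up to homotopy. We define its \emph{Lefschetz class} by
$$[D,\psi]=\sum_i(-1)^i[F^i,\psi^i].$$
By the defining relation of the trace, this depends neither on the lift nor on the resolution. The formula for composition remains valid when one of the two bimodules lies in $\cS$.

Let $(K,\omega)$ be a parabolic pair. Suppose that $d\in\Gamma$ is shortest in $dW_K$, and that it conjugates $(K,\omega)$ to another parabolic pair. For $P\in\cS_KR_\omega$ put ${}^dP=R_dPR_{d^{-1}}$, and define
$$\eta_d=[R_d,\id]:[P]\to[{}^dP].$$
By the composition formula, $\eta_d$ is natural with respect to all morphisms of $T(K,\omega)$.

\subsection{The Mackey formula}

\begin{prop}\label{mackey}
Let $P\in\cS_JR_\omega$ and $P'\in\cS_{J'}R_{\omega'}$. The space of morphisms $[P]\to[P']$ in $\Tr(\cS)$ is spanned by composites
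$$[P]\xrightarrow{\ b\ }[P_1]\xrightarrow{\ \eta_d\ }[{}^dP_1]\xrightarrow{\ a\ }[P'].$$
Here $d$ is shortest in $W_{J'}dW_J$ and satisfies $d\omega=\omega'd$, and $P_1\in\cS_KR_\omega$ with $K=J\cap d^{-1}J'd$. The morphism $b$ comes from $T(J,\omega)$, and $a$ comes from $T(J',\omega')$.
\end{prop}
\begin{proof}
Define the \emph{level} of $x\in\Gamma$ to be the least length in $W_{J'}xW_J$. Let $\mathcal F_n$ be the span of the classes $[B,\phi]$ with $B$ Bott--Samelson and supported in level $\le n$. It is stable under composition with $T(J,\omega)$ and $T(J',\omega')$. We show by induction on $n$, for all $P$ and $P'$, that $\mathcal F_n$ is spanned by the stated composites. We call an element or a bimodule \emph{lower} if it has level $<n$.

Apply Lemma \ref{global}(b) to the identity of $B$. This lets us assume that $B=B_1B_{\ul d}B_2$, where $B_1\in\cS_{J'}$, $B_2\in\cS_J$, and $d$ is shortest in its double coset, of length $n$. By duality, $[B,\phi]$ factors as
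$$[P]\to[B_2PB_2^\vee]\to[B_1^\vee P'B_1]\to[P'].$$
The outer maps come from $T(J,\omega)$ and $T(J',\omega')$, and the middle one has the form $[B_{\ul d},\phi']$. So we may assume that $B=B_{\ul d}$, and that $P$ and $P'$ are Bott--Samelson.

Suppose that $\phi:B_{\ul d}P\to P'B_{\ul d}$ factors through a lower Bott--Samelson bimodule $C$. By duality, $\phi=\psi\circ(f\ot1)$ for some $f:B_{\ul d}\to CP^\vee$. Then $[B_{\ul d},\phi]=[CP^\vee,(1\ot f)\psi]$, which lies in $\mathcal F_{n-1}$.

By Lemma \ref{global}(b), we may therefore assume that $\phi$ factors through $B_{\ul x}$, where $x$ lies in both supports and is not lower. This means that $x\in dW_J\omega\cap W_{J'}\omega'd$. Both $d\omega$ and $\omega'd$ are then shortest in the same double coset, so they are equal. Since $W_J\cap d^{-1}W_{J'}d=W_K$, we get $x=dk\omega$ with $k\in W_K$. We may choose the word $\ul x$ so that $B_{\ul x}=B_{\ul d}P_1$ with $P_1\in\cS_KR_\omega$.

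Now divide each of the three bimodules by its largest submodule with lower support. Then $\phi$ induces a composite
$$\psi:R_dP\to R_dP_1={}^dP_1R_d\to P'R_d.$$
The first arrow comes from a map $b:P\to P_1$, and the second from a map $a:{}^dP_1\to P'$. Hence $[R_d,\psi]=a\,\eta_d\,b$. We may lift $\psi$ to a chain map $F_dP\to P'F_d$ whose degree zero part is $\phi$. The other terms of $F_d$ are lower, so $[B_{\ul d},\phi]\equiv[R_d,\psi]$ modulo $\mathcal F_{n-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\bc$ and $\bc'$ be standard, of types $(J,\omega)$ and $(J',\omega')$. Put
$$\mathcal P(\bc,\bc')=\bigoplus_\gamma\Hom(\gamma c,c')\ot\cO(Y),$$
where $\gamma$ runs over all minimal elements of $\Gamma$ with $\gamma\bc=\bc'$. These spaces form a category in the evident way. We shall identify it with the full subcategory of $\Tr(\cS)$ on the objects $P_\bc$.

By Proposition \ref{cuspart}, there are no morphisms in $T(J,\omega)$ in either direction between $P_\bc$ and objects coming from a smaller $K$. The same holds for $P_{\bc'}$. So in Proposition \ref{mackey} only those $d$ contribute which conjugate $(J,\omega)$ to $(J',\omega')$. By naturality of $\eta_d$, the space $\Hom(P_\bc,P_{\bc'})$ is spanned by the composites $a\,\eta_d$, where $a:P_{d\bc}\to P_{\bc'}$ is a morphism of $T^{\rm cusp}(J',\omega')$.

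A minimal $\gamma$ with $\gamma\bc=\bc'$ carries $E(J,\omega)$ to $E(J',\omega')$, so it conjugates $W_J$ to $W_{J'}$. It is therefore uniquely a product $ud$, with $d$ as above and $u\in W_{J'}$ minimal for $dY$. Conversely, all such products are minimal. With Proposition \ref{cuspart}, this gives a linear surjection
$$\Phi:\mathcal P(\bc,\bc')\to\Hom_{\Tr(\cS)}(P_\bc,P_{\bc'}).$$
In particular there are no morphisms between objects attached to non-conjugate data.

To see that $\Phi$ is injective and multiplicative, we localize. Take $\chi\in Y$ very general, and let $\fo=\Gamma\chi$. Then every $\chi'\in\fo\cap Y$ has $W_{\chi'}=W_Y$, and
$$\Loc_\fo(P_\bc)=\bigoplus_{\chi'\in\fo\cap Y}c\ot\hat\cO_{Y,\chi'}.$$
By \eqref{crossed} and \eqref{product}, the morphisms between two such summands are sums of terms $\Hom(\gamma c,c')\ot\hat\cO_{Y,\chi'}$. So there is an evident functor $j$ from $\mathcal P$ to matrices over $\hat T_\fo$, which expands each function at the points $\chi'$. It is faithful.

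We claim that $\Loc_\fo\circ\Phi=j$. On the morphisms of $T^{\rm cusp}$ this holds by their construction. For $\eta_d$, note that $W_{\chi'}\subset W_J$, so $d$ is $\chi'$-minimal. Hence $R_d\ot\hat R_{\chi'}$ itself belongs to the local category, and its resolution $F_d\ot\hat R_{\chi'}$ is homotopy equivalent to it. The Lefschetz class $\eta_d$ thus localizes to $[\hat R_d,\id]$, which is $j(d)$. This proves the claim.

It follows that $\Phi$ is injective, hence bijective, and that $\Loc_\fo$ is faithful on our objects. Since $j$ and $\Loc_\fo$ are functors, so is $\Phi$.

The group $N_\bc$ acts on $T(W_Ym)$ through diagram automorphisms. By Lemma \ref{equivariant}, the lines $\Hom(\gamma c,c)$ have a multiplicative family of generators. So $\End(P_\bc)=\cO(Y)\rtimes N_\bc$, an algebra which is isomorphic to its opposite. Lemma \ref{generate} and Proposition \ref{bridge} now give the equivalence.

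Local finiteness can be tested on the generators $P_\bc$, and $\cO(Y)$ is finite over $R^{W_J}$. This gives the claim about admissible modules. \qed

\section{Duality, Jordan Decomposition and Examples}

We now work on $H$ again.

\subsection{Proof of Corollary \ref{cor}}
Let $\mathfrak z\subset\fa$ be the direction of $A$, and put $N=N_\bc$. The translations in $N$ form the lattice $\Lambda_1=\Lambda\cap\mathfrak z$. Their orbits on $Y$ are Zariski dense, and $\bar N=N/\Lambda_1$ is a subgroup of $W$.

(a) Orthogonal projection maps $\Lambda$ onto $X^*(A)\subset\mathfrak z$. It embeds $N$ with finite index in $N'=X^*(A)\rtimes\bar N$. The action of $N$ on $Y$ extends to $N'$. To see this, write $Y=Y_0\cdot\ex x$, where $x$ is the point of the fixed space of $\langle W_Y,m\rangle$ nearest to the origin; then $\bar N$ preserves $Y_0$.

So $\cO(Y)\rtimes N$ is Morita equivalent to $\cO(Y\times N'/N)\rtimes N'$. The set $N'/N$ is the finite abelian group $X^*(A)/\Lambda_1$, on which $\bar N$ acts by affine maps. Let $\Xi$ be its character group. Then $\cO(N'/N)\rtimes\bar N$ is a twisted group algebra of $\Xi\rtimes\bar N$. Our algebra is its smash product with $\cO(Y)\rtimes X^*(A)\cong D_q(A)$.

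(b) The algebra is finite over the Noetherian ring $\cO(Y)\rtimes\Lambda_1$. Consider an element with the fewest terms in a nonzero ideal, and commute it with functions. This shows that the ideal meets $\cO(Y)\ot\C[N^0]$. Since $\Lambda_1$ centralizes $N^0$ and has dense orbits, the intersection is generated by an $N$-stable ideal of $\C[N^0]$. This gives the simple factors. By Clifford theory, each factor is Morita equivalent to a crossed product of $\cO(Y)$ with a subgroup of finite index in $N/N^0$, whose cocycle is inflated from a finite quotient. The argument of (a) applies to it.

(c) The objects $[V]$ and the objects $P_\bc$ generate the same category. So $M$ has finite multiplicities if and only if it corresponds to a finite dimensional module. By (b), this happens exactly when $\dim Y=0$. In that case the algebra is the group algebra of a finite group.

(d) The skein module is the zeroth Hochschild homology of the skein category \cite{GJS}. For $\cO(Y)\rtimes N$ this is the space of $N$-coinvariants of $\bigoplus_n\cO(Y^n)$. The translations commuting with $n$ have dense orbits on each component of $Y^n$, so only the locally constant functions survive. \qed

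\subsection{Proof of Theorem \ref{duality}}
Pull everything back along $\ex$. The group $\tW$ acting on $H$ is replaced by
$$\mathbf W=(\Lambda\oplus\Psi^{-1}\Lambda^*)\rtimes W$$
acting on $\fh^*$. The hypersurfaces $e^\alpha=q^{k(\alpha,\alpha)}$ pull back to the fixed hyperplanes of the reflections
\begin{equation}\label{refl}
x\mapsto s_\alpha x+k\alpha+\Psi^{-1}l\alpha^\vee,\qquad k,l\in\ZZ.
\end{equation}

A cuspidal datum, up to conjugacy, is then the same as the following, up to $\mathbf W$-conjugacy:
\begin{itemize}
\item an affine subspace $\mathsf E\subset\fh^*$, together with the finite group $W_{\mathsf E}$ generated by the reflections \eqref{refl} which fix it pointwise;
\item a coset $mW_{\mathsf E}\subset\mathbf W$ whose common fixed locus is $\mathsf E$;
\item an element $c\in\Cusp(W_{\mathsf E}m)$, formed using any chamber.
\end{itemize}
If $\mathbf N$ is the stabilizer of this triple modulo $W_{\mathsf E}$, then $[Y/N_\bc]=[\mathsf E/\mathbf N]$ as analytic stacks.

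For $(G^\vee,-1/\Psi)$ the corresponding group is $(\Lambda^*\oplus\Psi\Lambda)\rtimes W$, with reflections $x\mapsto s_\alpha x+k\alpha^\vee+\Psi l\alpha$. Multiplication by $\Psi^{-1}$ carries this group to $\mathbf W$, and it carries these reflections to \eqref{refl}. The category $T(W_{\mathsf E}m)$ is defined by the action of $W_{\mathsf E}$ and $m$ on a vector space, and does not involve root lengths. So the data, and the stacks $[\mathsf E/\mathbf N]$, are the same on both sides.

By Theorem \ref{main}, admissible modules are the $\mathbf N$-equivariant sheaves on $\mathsf E$ which are unions of subsheaves of finite length. The blocks are determined by the action of $\mathbf N$ on the finite group $N^0$, which is the kernel of its action on $\mathsf E$. Both depend only on $\mathbf N$ acting on $\mathsf E$. \qed

\subsection{Proof of Theorem \ref{jordan}}
The group $G_s$ is connected, and its Weyl group is the stabilizer $W_s$ of $s$ \cite{St}. Since the decomposition $\chi=s\cdot\ex\lambda$ is unique, an element of $\tW$ fixes $\chi$ if and only if it lies in $\Lambda\rtimes W_s$ and fixes $\lambda$. Likewise $s_{\alpha,k}\in W_\chi$ if and only if $\alpha$ is a root of $G_s$ and $\langle\lambda,\alpha^\vee\rangle=k$.

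Thus the map $x\mapsto s\cdot\ex x$ identifies the formal neighborhood of $\lambda$ with that of $\chi$, together with the stabilizers and their reflection subgroups. By \eqref{crossed}, the category $\hat T_\fo$ for $G$ at $\chi$ is equivalent to the classical one for $G_s$ at $\lambda$. Propositions \ref{loc} and \ref{bridge} give the first claim.

By Lemma \ref{finite}, the equivalence matches the simple modules with finite multiplicities. These exist only if the stabilizer fixes no line. In the quantum case this forces $G_s$ to be semisimple, and in the classical case it forces $\lambda$ to be rational. The second claim now follows from Corollary \ref{cor}(c) and the discussion after Proposition \ref{clean}. \qed

\subsection{Examples}
We use Lusztig's classification of cuspidal character sheaves \cite{Lu1,Lu2}. In particular there is no unipotent one in type $A_1$.

\begin{example}
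Let $G=SL_2$. Apart from $Y=H$, the data have $W_Y=1$, with $m$ the nontrivial element of $\Omega$ and $Y$ one of its two fixed points. For each of them $N_\bc=\ZZ/2$. We recover the decomposition of \cite{GJV1} into $(D_q(H)\rtimes W)$-mod and four copies of $\mathrm{Vect}$.
\end{example}

\begin{example}
Let $G=Sp_4$. There are two classes of data with $\dim Y=1$. In both, $W_Y=1$, the element $m$ is a reflection outside $W_a$, and $N_\bc=\langle m\rangle\times(\ZZ\rtimes\ZZ/2)$. The semisimple centralizers are $Sp_4$, $Sp_4$ and $SL_2\times SL_2$, which carry $1$, $1$ and $4$ cuspidal character sheaves. Hence
$$\cC_{Sp_4}\simeq(D_q(H)\rtimes W)\text{-mod}\ \oplus\ \big((D_q(\C^\times)\rtimes\ZZ/2)\text{-mod}\big)^{\oplus4}\ \oplus\ \mathrm{Vect}^{\oplus6}.$$
By Theorem \ref{duality}, $\cC_{SO_5}$ also has eleven blocks, six of them cuspidal.
\end{example}

\begin{example}
Let $G=G_2$. Every element of $\tW$ which fixes a curve $Y$ pointwise lies in $W_Y$, so there are no data with $\dim Y=1$. The semisimple centralizers are $G_2$, $SO_4$ and $SL_3$, which carry $4$, $2$ and $6$ cuspidal character sheaves. Hence
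$$\cC_{G_2}\simeq(D_q(H)\rtimes W)\text{-mod}\ \oplus\ \mathrm{Vect}^{\oplus12}.$$
Each of the twelve cuspidal modules gives finite dimensional representations $F_{n,V}(M)$ of the elliptic braid groups, for all $n$ and $V$.
\end{example}

\end{document}
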